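\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Universality for eigenvalues of the Hessian]
{\bf Universality and loss of regularity for the intermediate eigenvalues of the Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $\lambda_j(D^2u)=0$ in a ball of $\R^N$ with a polynomial boundary datum $g$. For $j=1$ and $j=N$ the solution is the convex or the concave envelope of $g$, which is $C^{1,1}$ and semialgebraic. Our main result is that the intermediate eigenvalues are universal in the following sense. Let $f=\sum_n\theta^n\,h\circ\Phi^n$ be Lipschitz, with $\Phi$ and $h$ piecewise polynomial. If $j$ and $N-j$ are large, there is a polynomial $g$ whose solution coincides with $f$ on an open set. It follows that a solution with polynomial datum, which is always Lipschitz, may be twice differentiable at no point of an open set, and that its gradient may have no fractional derivative in $L^1$. Its zero set may even be undecidable. The proof consists of explicit strategies in a two-player game. Finally, for all $1<j<N$ we give a cubic datum for which the gradient of the solution jumps across a hyperplane.
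\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of solutions to
\begin{equation}\label{P}\tag{$\lambda_j,g$}
\left\{
\begin{array}{ll}
\lambda_j(D^2u)=0,\qquad &\mbox{ in }\Omega,\\[5pt]
u=g,\qquad &\mbox{ on }\partial\Omega,
\end{array}
\right.
\end{equation}
where $\lambda_1\le\dots\le\lambda_N$ are the eigenvalues of a symmetric $N\times N$ matrix. These $N$ equations are the branches of $\det D^2u=0$. Harvey and Lawson \cite{HL} proved existence and uniqueness in suitably curved domains. Blanc and Rossi \cite{BR} related the solutions to envelopes over affine subspaces and obtained them as limits of values of a game. We work in the most favourable setting: $\Omega$ is a ball and $g$ is a polynomial. The solution is then Lipschitz (Lemma \ref{lem.lip}), and we ask whether it is any better.

For $j=1$ and $j=N$ it is. The solution is the convex or the concave envelope of $g$, and it belongs to $C^{1,1}(\ol\Omega)$ by a theorem of Caffarelli, Nirenberg and Spruck \cite{CNS}. See \cite{OS,DF} for less regular data and \cite{Kr} for a general theory of degenerate convex equations. There are also positive results for $\sum a_i\lambda_i(D^2u)=0$ when an extreme eigenvalue is present, \cite{BGI,FV,FG,BHPR}. The recent paper \cite{Lip} shows that interior Lipschitz regularity holds precisely when $a_1+a_N>0$.

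For $1<j<N$ the operator is neither convex nor concave, and none of these results applies. There is no purely interior regularity, since a continuous function of at most $\min\{j-1,N-j\}$ variables is a solution. However, the singularities of such a function reach the boundary, so this says nothing about smooth data. The closest earlier examples that we know come from convex geometry. Martinez-Maure \cite{MM} and Panina \cite{Pa} found nonlinear $1$-homogeneous functions in $\R^3$, respectively $C^2$ and $C^\infty$ outside the origin, that satisfy $\lambda_2(D^2u)=0$. They have a single singular point. For other non-convex Hessian equations, singular solutions were constructed in \cite{NTV,MS}. All these examples are twice differentiable almost everywhere, and they leave room for a partial regularity theory, or for Sobolev estimates.

Our first result rules out both.

\begin{theorem}\label{teo.irreg}
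There is an integer $k_0$ such that, if $\min\{j,N-j\}\ge k_0$, one can find a polynomial $g$ and an open ball $U\subset B_1$ for which the solution to \eqref{P} in $\Omega=B_1$ has the following properties.
\begin{enumerate}
\item[(a)] The gradient of $u$ jumps across a dense family of parallel hyperplanes in $U$.
\item[(b)] For every $x_0\in U$, every $\alpha>0$ and every affine function $\ell$,
$$
\limsup_{x\to x_0}\frac{|u(x)-\ell(x)|}{|x-x_0|^{1+\alpha}}=\infty .
$$
\item[(c)] For every nonempty open set $U'\subset U$ and every $\alpha\in(0,1)$ we have $Du\notin W^{\alpha,1}(U')$. In particular, $D^2u$ is not a measure in $U'$.
\end{enumerate}
\end{theorem}

This is a special case of our main result, which allows one to prescribe the solution exactly on an open set. Let $Q=[0,1]^d$. A map defined on $Q$ is \emph{piecewise polynomial} if $Q$ is a finite union of closed convex polytopes on each of which the map agrees with a polynomial. We write points of $\R^N$ as $x=(s,\xi)\in\R^d\times\R^{N-d}$, and $\Phi^n$ denotes the $n$-th iterate of $\Phi$.

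\begin{theorem}\label{teo.main}
Let $\Phi:Q\to Q$ and $h:Q\to\R$ be piecewise polynomial, let $0<\theta<1$, and assume that
\begin{equation}\label{eq.f}
f(s)=\sum_{n=0}^\infty\theta^n\,h(\Phi^n(s))
\end{equation}
is Lipschitz in $Q$. Then there is an integer $k_0$, depending only on $d$ and on the number of pieces, with the following property. If $\min\{j,N-j\}\ge k_0$, there exist a ball $\Omega=B_R\subset\R^N$, a polynomial $g$ and $\eps_0>0$ such that the solution to \eqref{P} satisfies
$$
u(s,\xi)=f(s)\qquad\mbox{for all } s\in Q,\ |\xi|\le\eps_0 .
$$
If $\theta$, $\Phi$, $h$ and the polytopes are defined over $\mathbb Q$, then $R$ and the coefficients of $g$ can be taken rational.
\end{theorem}

The Lipschitz assumption is necessary, by Lemma \ref{lem.lip}, and it holds automatically when $\theta\operatorname{Lip}(\Phi)<1$. A dilation turns $B_R$ into the unit ball.

Series of the form \eqref{eq.f} include functions of Takagi type, and this gives Theorem \ref{teo.irreg}. They also record arbitrary computations. Notice that for $j=1$ Carath\'eodory's theorem expresses $u(x)$ as a minimum over simplices with vertices on $\partial\Omega$. Hence $u$ is semialgebraic and, for rational data, Tarski's algorithm decides whether $u(x)=0$. For the intermediate eigenvalues there can be no formula of this kind.

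\begin{theorem}\label{teo.undec}
If $j$ and $N-j$ are large enough, there is a polynomial $g$ with integer coefficients such that, for the solution to \eqref{P} in $B_1$, the set $\{x\in\mathbb Q^N\cap B_1: u(x)=0\}$ is undecidable.
\end{theorem}

The dimensions in these results are very large. Our proof gives $k_0<4\cdot10^5$ in Theorem \ref{teo.irreg}, and we have not tried to reduce this number. We do not know whether (b) or (c) can occur in low dimensions. On the other hand, $C^1$ regularity fails for every intermediate eigenvalue in every dimension.

\begin{theorem}\label{teo.cubic}
Let $1<j<N$ and write $x=(x_1,x_2,x_3,x',x'')$ with $x'\in\R^{j-2}$ and $x''\in\R^{N-j-1}$. The solution to \eqref{P} in $B_1$ with
$$
g(x)=x_3(x_1^2-x_2^2)+3\big(x_3^2-|x'|^2+|x''|^2\big)
$$
is $u(x)=g(x)+|x_3|(1-|x|^2)$.
\end{theorem}

Let us explain the idea behind Theorem \ref{teo.main}. In the game of \cite{BR}, Player I, the minimizer, can confine the token to any affine subspace of dimension $j$. Player II, the maximizer, can confine it to any affine subspace of dimension $N-j+1$. We split the variable $\xi$ into blocks. A displacement that is orthogonal to the current position in a block increases the squared norm of that block, whatever its sign (the same use of Pythagoras' theorem is made in \cite{KS}). The squared norms therefore behave as counters that can only grow, and the dimensions of the blocks determine which player controls which counter.

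We choose $g$ so that the play goes as follows. Player I announces a number $b$. He must then justify that $b=f(s)$ by running the recursion $f=h+\theta f\circ\Phi$ forever. He writes each step at a smaller scale than the previous one, so the whole computation takes place before the token leaves the ball. Player II forces the computation to go on, and she can end the game at any time to collect a fine for any violated rule. The main estimate says that violations of size $\delta$ can falsify the result of the entire infinite computation by at most $C\delta$. A fixed fine is therefore enough, and the value is exactly $f(s)$.

Performing infinitely many steps at shrinking scales is a device from the theory of hybrid systems, \cite{AM}. The encoding of machines by piecewise affine maps that we use for Theorem \ref{teo.undec} goes back to \cite{Mo,KCG}. For universality results for other equations, obtained by different methods, see \cite{Ta,CMPP}.

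\begin{remark}{\rm
The proof of Theorem \ref{teo.main} uses the equation only through the maximum principle on affine subspaces, Lemma \ref{lem.max}. For the $j$-th eigenvalue of the complex Hessian this lemma holds on complex affine subspaces, with the same proof. Taking complex blocks, and letting $s$ be the real part of the first $d$ coordinates, one obtains Theorems \ref{teo.irreg}, \ref{teo.main} and \ref{teo.undec} for the intermediate branches of the homogeneous complex Monge--Amp\`ere equation in a ball. For the extreme branches the solution is locally $C^{1,1}$, \cite{BT}.}
\end{remark}

The rest of the paper is arranged as follows. Section \ref{sect-prelim} contains the facts about viscosity solutions that we need. In Section \ref{sect-counters} we introduce the counters and the moves of the players, and in Section \ref{sect-datum} we construct the polynomial $g$. The two strategies, which prove Theorem \ref{teo.main}, are given in Section \ref{sect-strat}. Theorems \ref{teo.irreg}, \ref{teo.undec} and \ref{teo.cubic} are proved in Section \ref{sect-ex}.

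\section{Preliminaries}\label{sect-prelim}

Throughout the paper $\Omega=B_R$ is an open ball centered at the origin. Solutions are understood in the viscosity sense, see \cite{CIL}.

\begin{definition}
A function $u\in C(\ol\Omega)$ is a subsolution if $\lambda_j(D^2\phi(x))\ge0$ whenever $\phi\in C^2$ and $u-\phi$ has a local maximum at $x\in\Omega$. It is a supersolution if $\lambda_j(D^2\phi(x))\le0$ whenever $u-\phi$ has a local minimum at $x\in\Omega$. It solves \eqref{P} if it is both and $u=g$ on $\partial\Omega$.
\end{definition}

\begin{theorem}[\cite{HL}]
For every $g\in C(\partial\Omega)$ problem \eqref{P} has a unique solution $u\in C(\ol\Omega)$. Moreover, in any bounded open set, a subsolution that lies below a supersolution on the boundary lies below it in the whole set.
\end{theorem}

The next two lemmas are known, and we include their short proofs.

\begin{lemma}\label{lem.lip}
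If $g\in C^2(\ol\Omega)$, the solution to \eqref{P} is Lipschitz in $\ol\Omega$.
\end{lemma}

\begin{proof}
For $x,y\in\partial\Omega$ we have $|x-y|^2=2(R^2-\langle x,y\rangle)$. Hence, for $C$ large, $g$ lies on $\partial\Omega$ between the two affine functions
$$
x\mapsto g(y)+\langle Dg(y),x-y\rangle\pm C(R^2-\langle x,y\rangle).
$$
By comparison, $|u(x)-u(y)|\le C'|x-y|$ for $x\in\ol\Omega$ and $y\in\partial\Omega$. Now compare $u(\cdot+z)$ with $u\pm C'|z|$ in $\Omega\cap(\Omega-z)$.
\end{proof}

The second lemma is part of the geometric description of solutions in \cite{HL,BR}.

\begin{lemma}\label{lem.max}
Let $u$ solve \eqref{P}, let $S$ be an affine subspace and let $O\subset S\cap\Omega$ be nonempty and relatively open, with relative boundary $\partial O$. If $\dim S\ge j$, then $\max_{\ol O}u=\max_{\partial O}u$. If $\dim S\ge N-j+1$, then $\min_{\ol O}u=\min_{\partial O}u$.
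\end{lemma}

\begin{proof}
Suppose that the first claim fails. For $\eps>0$ small, all the maximum points of $u+\eps|x|^2$ in $\ol O$ lie in $O$. Let $x_n$ maximize $u+\eps|x|^2-n\dist(x,S)^2$ among the points of $\ol\Omega$ whose orthogonal projection on $S$ is in $\ol O$. A subsequence of $x_n$ converges to one of those maximum points, so for some $n$ the point $x_n$ is an interior local maximum. But the Hessian of $n\dist(x,S)^2-\eps|x|^2$ has the eigenvalue $-2\eps$ with multiplicity at least $j$, a contradiction. The second claim follows since $-u$ solves the equation with index $N-j+1$.
\end{proof}

\section{A game with counters}\label{sect-counters}

Let $\mathcal A$ be a finite set and consider a splitting
\begin{equation}\label{eq.split}
\R^N=\R^d\times\prod_{\alpha\in\mathcal A}\R^{N_\alpha+1},\qquad x=(s,(\xi_\alpha)_{\alpha\in\mathcal A}),
\end{equation}
with $N_\alpha\ge0$. We call the function $|\xi_\alpha|^2$ a \emph{counter} and $N_\alpha$ its \emph{weight}. The weight of a set of counters is the sum of their weights.

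\begin{lemma}\label{lem.move}
Let $u$ solve \eqref{P}, let $x\in\Omega$, let $\mathcal J$ be a set of counters, and let $\chi$ be a continuous function with $\chi(x)<0$. If the weight of $\mathcal J$ is at least $j$, there is $x'\in\ol\Omega$ with $u(x')\ge u(x)$ such that:
\begin{enumerate}
\item from $x$ to $x'$ the variable $s$ and the counters outside $\mathcal J$ do not change, the counters in $\mathcal J$ do not decrease, and $|x'|>|x|$;
\item $\chi(x')\le0$, and either $\chi(x')=0$ or $x'\in\partial\Omega$.
\end{enumerate}
If the weight of $\mathcal J$ is at least $N-j+1$, the same holds with $u(x')\le u(x)$.
\end{lemma}

\begin{proof}
For $\alpha\in\mathcal J$ choose a subspace $V_\alpha\subset\R^{N_\alpha+1}$ of dimension $N_\alpha$ orthogonal to $\xi_\alpha$. For $v\in V_\alpha$ we have $|\xi_\alpha+v|^2=|\xi_\alpha|^2+|v|^2$. Apply Lemma \ref{lem.max} with $S=x+\bigoplus_{\alpha\in\mathcal J}V_\alpha$ and $O=S\cap\Omega\cap\{\chi<0\}$.
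\end{proof}

In the first case we say that \emph{Player I releases $\mathcal J$ until $\chi=0$}, and in the second that \emph{Player II releases $\mathcal J$ until $\chi=0$}. The player chooses $\mathcal J$ and the stopping rule, but has no control over which counters of $\mathcal J$ actually grow. In what follows a move is just an application of Lemma \ref{lem.move}. Moves of Player I give upper bounds for $u$, and moves of Player II give lower bounds.

\section{The boundary datum}\label{sect-datum}

Fix $\Phi$, $h$, $\theta$ and $f$ as in Theorem \ref{teo.main}. Write $Q=P_1\cup\dots\cup P_m$, where the $P_\pi$ are nonempty polytopes on which $\Phi$ and $h$ agree with polynomials $\Phi_\pi$ and $h_\pi$ of degree at most $E$, with $E\ge1$. The equation is invariant under multiplication by positive constants, so we may assume that $|f|\le1$. We have
\begin{equation}\label{eq.rec}
f=h+\theta\,f\circ\Phi\qquad\mbox{in }Q .
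\end{equation}
We extend $f$ to a Lipschitz function on $\R^d$. We also fix a rational $\kappa\in(0,1)$ so close to $1$ that
$$
\theta=\kappa^p\qquad\mbox{with } p\ge E+2 .
$$

\subsection{Records}
A \emph{record} is a vector $\zeta=(Z,Y,r)\in\R^d\times\R\times\R$, and $r$ is its \emph{scale}. When $r>0$ it stands for the claim that $f(Z/r)=Y/r$, and we define its \emph{defect} by
$$
e(\zeta)=r^p\Big(\frac Yr-f\Big(\frac Zr\Big)\Big).
$$
This function is locally Lipschitz in $\{r>0\}$ and homogeneous of degree $p$.

For each $\pi$ let $\mathcal L_\pi$ be the following list of polynomials in two records $\zeta,\zeta'$:
\begin{gather*}
r-1,\qquad \pm(r'-\kappa r),\qquad \pm Y-r,\qquad r\,\ell(Z/r),\\
\pm r^E\Big(\frac{Z'}{\kappa r}-\Phi_\pi\Big(\frac Zr\Big)\Big),\qquad
\pm r^E\Big(\frac Yr-h_\pi\Big(\frac Zr\Big)-\theta\frac{Y'}{\kappa r}\Big).
\end{gather*}
Here $\ell$ runs over a finite family of affine functions with $P_\pi=\bigcap\{\ell\le0\}$, and vector expressions are read component by component. We say that $(\zeta,\zeta')$ is an \emph{$\eps$-link} if, for some $\pi$, all the polynomials in $\mathcal L_\pi$ are at most $\eps$ at $(\zeta,\zeta')$. The pair $(0,0)$ is a $0$-link. By \eqref{eq.rec}, for $s\in Q$, so are any two consecutive terms of the sequence
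\begin{equation}\label{eq.orbit}
\zeta_n=\kappa^n\big(\Phi^n(s),\,f(\Phi^n(s)),\,1\big),\qquad n\ge0 .
\end{equation}

Links almost preserve the defect, and errors made at small scales have little effect.

\begin{lemma}\label{lem.chain}
There are constants $c_0,C>0$ with the following property. Let $(\zeta,\zeta')$ and $(\zeta',\zeta'')$ be $\eps$-links. Assume that one of the three scales, call it $\bar r$, is positive and that $\eps\le c_0\min\{1,\bar r\}^E$. Then the middle scale $\rho=r'$ satisfies $0<\rho\le2$,
$$
\min\{r-r',\ r'-r'',\ r''\}\ge\rho/C,\qquad |\zeta|+|\zeta'|+|\zeta''|\le C\rho,
$$
and the defects of the three records differ by at most $C\eps\rho^2$.
\end{lemma}

A triple that satisfies the hypotheses of this lemma will be called an \emph{$\eps$-chain}.

\begin{proof}
We have $|r'-\kappa r|,|r''-\kappa r'|\le\eps\le c_0\bar r$ and $r\le1+\eps$. For $c_0$ small, this shows that the three scales are comparable to $\bar r$, and gives the stated bounds for them.

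Put $\eta=\eps\rho^{-E}$, so that $\eta\le Cc_0$ and $\eps/\rho\le C\eta$. Consider the first link, with its index $\pi$, and write $z=Z/r$, $y=Y/r$, $z'=Z'/r'$, $y'=Y'/r'$. We have $|y|\le1+C\eta$ and $\ell(z)\le C\eta$ for every $\ell$. The distance to a nonempty polytope is bounded by a constant times the largest violation of its defining inequalities, \cite{Ho}. Hence there is $\bar z\in P_\pi$ with $|z-\bar z|\le C\eta$. The remaining inequalities give
$$
r'=\kappa r(1+O(\eta)),\qquad z'=\Phi(\bar z)+O(\eta),\qquad \theta y'=y-h(\bar z)+O(\eta).
$$
In particular $|\zeta|+|\zeta'|\le C\rho$. Since $f$ is Lipschitz, \eqref{eq.rec} yields
$$
\theta\,(y'-f(z'))=y-f(z)+O(\eta).
$$
We multiply by $r^p$ and use that $(r')^p=\theta r^p(1+O(\eta))$ to obtain
$$
|e(\zeta')-e(\zeta)|\le C\eta\rho^p=C\eps\rho^{p-E}\le C\eps\rho^2 .
$$
The second link is treated in the same way.
\end{proof}

\subsection{The memory and the counters}
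The \emph{memory} is a vector
$$
X=\big(\zeta^1,\zeta^2,\zeta^3,\zeta^4,\ (\omega_w)_{w\in W},\ b,\ \hat\nu\big)\in\R^{n_0},\qquad n_0=4(d+2)+4m^2+2 .
$$
It consists of four records $\zeta^k=(Z^k,Y^k,r^k)$, indexed modulo $4$, a family of real numbers $\omega_w$ that we call \emph{flags}, a real number $b$, the \emph{bid}, and an auxiliary real number $\hat\nu$. The flags are indexed by $w=(k,\pi,\pi')\in W=\Z_4\times\{1,\dots,m\}^2$, and $k$ is the \emph{type} of $w$. We let $\mathcal L_w$ consist of the polynomials of $\mathcal L_\pi$ evaluated at $(\zeta^{k+1},\zeta^{k+2})$ and those of $\mathcal L_{\pi'}$ evaluated at $(\zeta^{k+2},\zeta^{k+3})$. We say that $w$ is \emph{true} if all of them are nonpositive. Thus a flag of type $k$ asserts that the three records other than $\zeta^k$ are consecutive steps of the recursion.

There will be seven counters named
$$
a_1,\ a_2,\ a_3,\ a_4,\ \mu,\ \mu',\ \nu,
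$$
and further counters $t_i$, indexed by a disjoint union $I=I_0\cup I_1\cup\dots\cup I_4$. Each $i\in I$ carries a vector $v_i\in\R^{n_0}$, and the memory is the function of $x$ given by
$$
X=\sum_{i\in I}t_i\,v_i .
$$
The set $I_0$ of \emph{free} counters has one element for each of the vectors $0$ and $\pm$ the coordinate vectors of $\R^{n_0}$. For $l=1,\dots,4$, the set $I_l$ consists of
\begin{itemize}
\item \emph{work} counters: one for each of the vectors $0$ and $\pm$ the coordinate vectors of $\zeta^l$ and $\zeta^{l+1}$;
\item \emph{raising} counters: one for the coordinate vector of each flag of type $l+2$ or $l+3$;
\item \emph{lowering} counters: one for minus the coordinate vector of each flag of type $l$ or $l+1$.
\end{itemize}

Now we choose the weights. Let $B$ be the cardinality of $I$. Each $a_l$ has weight $N_a$ and each $t_i$ has weight $N_t$, where
\begin{gather*}
N_a=d+B+8,\qquad N_t=4N_a,\qquad N_\mu=BN_t+N_a,\\
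N_{\mu'}=j-N_\mu-N_t,\qquad N_\nu=N-j+1-N_\mu .
\end{gather*}
Set $k_0=2N_\mu+N_t$, which depends only on $d$ and $m$. If $\min\{j,N-j\}\ge k_0$, then $N_{\mu'}\ge N_\mu$ and $N_\nu\ge0$. There are $B+7$ counters, and
$$
d+(B+7)+4N_a+BN_t+N_\mu+N_{\mu'}+N_\nu=N,
$$
so we do have a splitting \eqref{eq.split}. The sets
\begin{equation}\label{eq.setsI}
\{\mu,\mu',t_i\}\quad(i\in I),\qquad\{\mu,\mu',a_1,a_2,a_3,a_4\}
\end{equation}
have weight $j$, and Player I can release them. The sets
\begin{equation}\label{eq.setsII}
\mathcal J_l=\{\nu,a_l\}\cup\{t_i:i\in I\}\quad(l=1,\dots,4),\qquad\{\nu,\mu\},\qquad\{\nu,\mu'\}
\end{equation}
have weight at least $N-j+1$, and Player II can release them.

\subsection{The rules and the polynomial}
Fix an integer $L\ge n_0+7+3(d+2)/(1-\kappa)$ and define
\begin{gather*}
\sigma=L-\sum_{i\in I_0}t_i,\qquad \tau=\sum_{i\ \mathrm{work}}t_i,\qquad \beta_l=1+a_l-\sum_{i\in I_l}t_i,\\
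A=a_1+a_2+a_3+a_4,\qquad \Sigma=A+\sum_{i\in I}t_i .
\end{gather*}
We think of $\sigma$ as the remaining credit for free moves, of $\tau$ as the work done, and of $\beta_l$ as a debt. Player II creates this debt by increasing $a_l$, and Player I has to pay it with counters from $I_l$.

Let $\mathcal F$ be the following list of polynomials:
\begin{gather}
\pm\beta_l\quad(l=1,\dots,4),\qquad -\omega_w,\qquad \omega_wP\quad(w\in W,\ P\in\mathcal L_w),\label{eq.F1}\\
\pm\big(\zeta^1-(s,b,1)\big)-2(A-1)^2,\qquad 1-\sum_{w\ \mathrm{of\ type}\ 4}\omega_w-(A-1)^2 .\label{eq.F2}
\end{gather}
Player I will try to keep them nonpositive. Then \eqref{eq.F1} says that debts are paid and that only true flags are raised, while \eqref{eq.F2} fixes the start of the computation at the moment when $A=1$. Choose an integer $M_1\ge1$ such that every $\varphi\in\mathcal F$ is at most $M_1-1$ when $s\in Q$, $X\in[-1,1]^{n_0}$, $0\le A\le1$ and all $|\beta_l|\le2$. The \emph{rules} $\psi_1,\dots,\psi_{q_0}$ are the polynomials
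\begin{equation}\label{eq.rules}
-\sigma,\qquad \tau-L,\qquad \sigma-4L(A-1)^2,\qquad \varphi-M_1\sigma\quad(\varphi\in\mathcal F).
\end{equation}
Neither the rules nor the memory depend on $\mu$, $\mu'$ or $\nu$.

Let $\Lambda_1,\dots,\Lambda_{q_0}$ be the Lagrange polynomials for the nodes $1,\dots,q_0$. Since their sum is $1$, we have $\sum_q\Lambda_q^2\ge1/q_0$. Our boundary datum is
\begin{equation}\label{eq.g}
g=b+M\sum_{q=1}^{q_0}\Lambda_q(\mu)^2\,\psi_q+K(\nu-\hat\nu)^2 .
\end{equation}
It is a polynomial in $x$, with rational coefficients if the data are rational.

The remaining constants are chosen in the following order. First we take two integers $T$ and $M$, large in terms of all the previous choices. In particular $M\ge\max\{3q_0,L+2\}$, and the other requirements appear in Section \ref{sub.II}. Next we take an integer $R$ with $R^2\ge d+2T+q_0+2$. At a point of $\partial\Omega$ with $s\in Q$, $\Sigma\le T$, $\mu\le q_0$ and $\mu'\le1$ we then have $\nu\ge T+1$ and $|\hat\nu|\le T$. Hence we can choose an integer $K\ge16$ such that
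\begin{equation}\label{eq.K}
g>1\quad\mbox{on}\quad\partial\Omega\cap\{s\in Q,\ \Sigma\le T,\ \mu\le q_0,\ \mu'\le1\}.
\end{equation}
Finally, $\eps_0=K^{-1/4}$.

\section{Strategies}\label{sect-strat}

Let $u$ be the solution with datum \eqref{eq.g}, and fix $x_0=(s,\xi)$ with $s\in Q$ and $|\xi|\le\eps_0$. At $x_0$ the sum of all the counters is at most $K^{-1/2}\le1/4$. The variable $s$ never changes in this section. Theorem \ref{teo.main} follows from Lemmas \ref{lem.upper} and \ref{lem.lower}.

\subsection{A strategy for Player I}
Player I bids $f(s)$ and computes honestly.

\begin{lemma}\label{lem.upper}
It holds that $u(x_0)\le f(s)$.
\end{lemma}

\begin{proof}
By releasing $\{\mu,\mu',t_i\}$, Player I can increase any $t_i$ by any prescribed amount, unless $\partial\Omega$ is reached on the way. The only other counters that change are $\mu$ and $\mu'$, and $u$ does not decrease.

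\medskip
\emph{Step 1. The opening.} Let $\zeta_n$ be given by \eqref{eq.orbit}. Let $X^0$ be the memory with records $(\zeta_0,\zeta_1,\zeta_2,0)$, with $b=f(s)$ and $\hat\nu=\nu(x_0)$, and with all flags equal to $0$ except for one true flag of type $4$, which equals $1$.

First, Player I uses the free counters to bring $X$ to $X^0$, one coordinate at a time. This takes a total amount of at most $n_0+1/4$. Next, for each $l$, he uses the work counter of $I_l$ with $v_i=0$ to bring $\beta_l$ from its initial value, which lies in $[3/4,5/4]$, to $0$. Observe that
\begin{equation}\label{eq.tauA}
\tau\le A+4\qquad\mbox{whenever all }\beta_l\ge0 .
\end{equation}
During these moves $X\in[-1,1]^{n_0}$, $A\le1/4$, $0\le\beta_l\le2$, $1\le\sigma\le L$, $\tau<6$ and $K(\nu-\hat\nu)^2\le1$. Therefore all the rules are at most $-1$, and
$$
g\le1-M/q_0+1\le-1\le f(s).
$$
Finally he uses the free counter with $v_i=0$ to bring $\sigma$ to $0$. During this move $X=X^0$ and all the rules are nonpositive, so again $g\le f(s)$.

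If $\partial\Omega$ is reached during the opening, the lemma follows. Otherwise we arrive at a point where $u\ge u(x_0)$, $X=X^0$, $\sigma=0$, all $\beta_l=0$ and $\tau<6$.

\medskip
\emph{Step 2. The plan.} We define a path $\gamma:[0,\tau_\infty]\to(\R^{d+2})^4$ for the four records. It equals $(\zeta_0,\zeta_1,\zeta_2,0)$ on $[0,6]$. Then, for $n=3,4,\dots$ in turn, it changes the record number $n+1$ (modulo $4$) into $\zeta_n$, one coordinate at a time and with unit speed. Since $\zeta_n\in[-\kappa^n,\kappa^n]^{d+2}$, the total time satisfies $\tau_\infty\le6+3(d+2)/(1-\kappa)\le L$. The path is continuous if we set $\gamma(\tau_\infty)=0$, and all its coordinates lie in $[-1,1]$.

While the record number $k=n+1$ is being changed, the records $k+1$, $k+2$, $k+3$ are $\zeta_{n-3},\zeta_{n-2},\zeta_{n-1}$, so some flag of type $k$ is true. At $\gamma(\tau_\infty)$ all the flags are true.

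For $\eps>0$ let $\mathcal S$ be the set of points of $\ol\Omega$, with the given $s$, at which
\begin{gather*}
u\ge u(x_0),\qquad\sigma=0,\qquad b=f(s),\qquad\hat\nu=\nu,\qquad0\le\beta_l\le\eps\quad(l=1,\dots,4),\\
\tau\le\tau_\infty,\qquad(\zeta^1,\zeta^2,\zeta^3,\zeta^4)=\gamma(\tau),
\end{gather*}
and one of the following holds:
\begin{enumerate}
\item[(i)] $\tau\le6$ and $X=X^0$;
\item[(ii)] $\tau\ge6$, and either all flags vanish, or exactly one does not, and this one is positive and true.
\end{enumerate}
The set $\mathcal S$ is compact, and it is not empty by Step 1. For $\tau=6$, (i) implies (ii).

All the rules are at most $\eps$ on $\mathcal S$. Only \eqref{eq.F2} needs a comment. If $\tau<6$, these polynomials are nonpositive because $X=X^0$. If $\tau\ge6$, they are nonpositive because $A\ge2$, by \eqref{eq.tauA}. Hence $g\le f(s)+C\eps$ on $\mathcal S$, with $C$ independent of $\eps$.

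\medskip
\emph{Step 3. Player I can stay in $\mathcal S$.} Let $x$ be a point of $\mathcal S$ of largest norm, and suppose that $x\in\Omega$. If all the debts vanish at $x$, Player I releases $\{\mu,\mu',a_1,\dots,a_4\}$ until $A$ has grown by $\eps$. Otherwise $\beta_l>0$ for some $l$, and he increases by a sufficiently small amount one counter of $I_l$, chosen as follows.
\begin{itemize}
\item If $\tau<6$, he takes the work counter with $v_i=0$.
\item If $\tau\ge6$ and a flag is positive, he takes the counter of $I_l$ that raises or lowers this flag. There is exactly one.
\item If $6\le\tau<\tau_\infty$, all flags vanish, and $\gamma$ is about to change the record $l$ or $l+1$, he takes the work counter that follows $\gamma$.
\item In the remaining case all flags vanish and, by Step 2, some flag of type $l+2$ or $l+3$ is true. He takes the counter that raises it.
\end{itemize}
In each case Lemma \ref{lem.move} gives a point of $\mathcal S$ with larger norm, a contradiction. Therefore $x\in\partial\Omega$ and $u(x_0)\le u(x)=g(x)\le f(s)+C\eps$. We conclude by letting $\eps\to0$.
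\end{proof}

\subsection{A strategy for Player II}\label{sub.II}
We call a point \emph{reachable} if it is obtained from $x_0$ by finitely many moves in which Player II releases one of the sets $\mathcal J_l$ in \eqref{eq.setsII}, and if $\Sigma\le T$ there. At a reachable point $\mu,\mu'\le1/4$ and, by Lemma \ref{lem.upper}, $u\le u(x_0)\le1$. From such a point Player II can enforce any rule.

\begin{lemma}\label{lem.audit}
Every reachable point $x$ belongs to $\Omega$, and
\begin{equation}\label{eq.audit}
b(x)+M\psi_q(x)\le u(x_0)\qquad\mbox{for }q=1,\dots,q_0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq.K}, $x\notin\partial\Omega$. Player II releases $\{\nu,\mu\}$ until $\mu=q$. The value of $u$ stays at most $1$, so by \eqref{eq.K} the new point is in $\Omega$, and hence $\mu=q$ there. Then she releases $\{\nu,\mu'\}$ with $\chi\equiv-1$, and arrives at a point $x'\in\partial\Omega$. The bid and the rules have not changed, and so
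$$
u(x_0)\ge u(x')=g(x')\ge b(x)+M\psi_q(x).\qedhere
$$
\end{proof}

\begin{lemma}\label{lem.lower}
If $T$ and $M$ are large enough, then $u(x_0)\ge f(s)$.
\end{lemma}

\begin{proof}
In this proof the constants $C,C_1,C_2$ do not depend on $T$, $M$, $R$, $K$ or $x_0$.

\medskip
\emph{Step 1. Rough bounds.} Only the free counters change the bid, so $|b|\le L-\sigma$. At a reachable point, \eqref{eq.audit} for the rule $-\sigma$ gives $-M\sigma\le1+L-\sigma$. As $M\ge L+2$, it follows that
\begin{equation}\label{eq.rough}
-1\le\sigma\le L,\qquad|b|\le L+1,\qquad\psi_q\le\frac{L+2}{M}\le1\quad\mbox{for all }q .
\end{equation}
In particular, $\tau\le L+1$ and $|\beta_l|\le1+M_1L$ at every reachable point.

\medskip
\emph{Step 2. The start of the computation.} From $x_0$, Player II releases $\mathcal J_1$ until $\max\{A-1,\Sigma-T\}=0$. She arrives at a reachable point $x_1$, where
$$
\Sigma=A+(L-\sigma)+\sum_l(1+a_l-\beta_l)\le C .
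$$
If $T$ is larger than this constant, then $A(x_1)=1$. Put
\begin{equation}\label{eq.delta}
b_1=b(x_1),\qquad\delta_1=\frac{u(x_0)-b_1}{M}\le\frac{L+2}M .
\end{equation}
At $x_1$ the first and third rules in \eqref{eq.rules} equal $\mp\sigma$, so $|\sigma(x_1)|\le\delta_1$ by \eqref{eq.audit}. In particular $\delta_1\ge0$. Fix any $\delta$ with $\delta_1<\delta\le(L+3)/M$. We will prove that
\begin{equation}\label{eq.goal}
|b_1-f(s)|\le C\delta .
\end{equation}

Let $x$ be $x_1$ or a reachable point obtained from $x_1$, and let $F=\sigma(x_1)-\sigma(x)\ge0$ be the total increase of the free counters. Then $|b(x)-b_1|\le F$, so \eqref{eq.audit} gives $\psi_q(x)\le\delta+F/M$ for all $q$. For the rule $-\sigma$ this implies $F\le2\delta+F/M$. Since also $\sigma(x)\le\delta$, we conclude that
\begin{equation}\label{eq.fine}
F\le4\delta\qquad\mbox{and}\qquad\varphi(x)\le C\delta\quad\mbox{for all }\varphi\in\mathcal F .
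\end{equation}

At $x_1$, by \eqref{eq.F2} and \eqref{eq.fine}, we have
\begin{equation}\label{eq.start}
|\zeta^1-(s,b_1,1)|\le C\delta,
\end{equation}
and some flag of type $4$ is at least $1/C$. Here we use that $\delta$ is small when $M$ is large. By \eqref{eq.F1}, $(\zeta^1,\zeta^2,\zeta^3)$ is then a $C\delta$-chain at $x_1$.

\medskip
\emph{Step 3. The rounds.} We construct reachable points $x_1,x_2,\dots$, each obtained from the previous one, with the following properties.
\begin{enumerate}
\item[(H1)] At $x_n$, for some $k$, the triple $(\zeta^{k+1},\zeta^{k+2},\zeta^{k+3})$ is an $\eps_n$-chain with $\eps_n\le C_1\delta/\rho_n$. Here $\rho_n$ is the scale of its middle record. We call $e_n$ the defect of this record.
\item[(H2)] From $x_n$ to $x_{n+1}$, the work $\tau$ grows by at least $\rho_n/C_1$, and the sum of all the raising counters grows by at most $2\rho_n$.
\end{enumerate}
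We have (H1) for $n=1$. Suppose that $x_1,\dots,x_n$ have been constructed. By (H2), the bound $\tau\le L+1$ and the bound $\rho_n\le2$,
\begin{equation}\label{eq.sum}
\rho_1+\dots+\rho_n\le C_1(L+1)+2 .
\end{equation}
We stop if $\rho_n^p<C_2\delta$, where $C_2$ is a large constant. Otherwise, writing $\rho=\rho_n$, we have
\begin{equation}\label{eq.small}
\delta\le C\rho^{E+1}/C_2,
\end{equation}
and we construct $x_{n+1}$ as follows.

The indices of the records are cyclic, so there is $l$ with $r^l\le r^{l+1}$ at $x_n$. By Lemma \ref{lem.chain}, $r^{k+1}>r^{k+2}>r^{k+3}$. Hence $k\in\{l,l+1\}$, and both $\zeta^{l+2}$ and $\zeta^{l+3}$ belong to the chain at $x_n$. Player II releases $\mathcal J_l$ until the sum of the raising counters of $I_l$ has grown by $\rho$, or until $\Sigma=T$. Let $x_{n+1}$ be the resulting reachable point.

For $l'\ne l$, the counter $a_{l'}$ has not changed, and $|\beta_{l'}|\le C\delta$ both at $x_n$ and at $x_{n+1}$. Together with \eqref{eq.fine}, this shows that
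\begin{equation}\label{eq.others}
\mbox{the counters $t_i$ with $i\notin I_l$ have grown by at most $C\delta$ in total.}
\end{equation}
By \eqref{eq.small} this amount is at most $\rho$, which gives the second half of (H2).

Let us check that $\Sigma(x_{n+1})<T$. The free counters and the work counters are bounded by Step 1. The raising counters are bounded because of (H2), \eqref{eq.sum} and the bound for $\Sigma(x_1)$. Since all the flags are at least $-C\delta$, the lowering counters are bounded as well. Finally, so is $a_{l'}=\beta_{l'}-1+\sum_{i\in I_{l'}}t_i$ for each $l'$. Thus $\Sigma(x_{n+1})\le C(1+C_1)$, and we take $T$ larger than this constant.

It follows that the raising counters of $I_l$ have grown by exactly $\rho$ in total. One of them, associated with a flag $w$ of type $l+2$ or $l+3$, has grown by at least $\rho/(2m^2)$. No counter of $I_l$ lowers this flag, and $\omega_w(x_n)\ge-C\delta$. By \eqref{eq.others} and \eqref{eq.small}, $\omega_w(x_{n+1})\ge\rho/(4m^2)$. Now \eqref{eq.fine} shows that, at $x_{n+1}$, every polynomial in $\mathcal L_w$ is at most
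$$
\eps_{n+1}:=C\delta/\rho .
$$
So one of the triples $(\zeta^{l+3},\zeta^l,\zeta^{l+1})$ and $(\zeta^l,\zeta^{l+1},\zeta^{l+2})$ consists of two $\eps_{n+1}$-links.

Call $\zeta^*$ the record $\zeta^{l+3}$ or $\zeta^{l+2}$ that appears in this triple. It belonged to the chain at $x_n$, and no counter of $I_l$ changes it. By \eqref{eq.others} it has moved by at most $C\delta$, so its scale is still between $\rho/C$ and $C\rho$. By \eqref{eq.small}, if $C_2$ is large, the new triple is an $\eps_{n+1}$-chain. Lemma \ref{lem.chain} now gives
$$
\rho/C\le\rho_{n+1}\le C\rho\qquad\mbox{and}\qquad r^l-r^{l+1}\ge\rho/C\quad\mbox{at }x_{n+1}.
$$
The first estimate proves (H1) at $x_{n+1}$. As for the second, recall that $r^l-r^{l+1}\le0$ at $x_n$. The records are changed only by work counters and free counters, and the latter have grown by at most $4\delta$. Hence $\tau$ has grown by at least $\rho/C$, which completes (H2). The constants obtained in (H1) and (H2) come from \eqref{eq.fine} and Lemma \ref{lem.chain}. They depend neither on $n$ nor on $C_1$, so $C_1$ and $C_2$ can be fixed once and for all.

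We also need to compare the defects. On the set $\{r\ge\rho/C,\ |\zeta|\le C\rho\}$ the function $e$ has Lipschitz constant $C\rho^{p-1}$, by homogeneity. We pass from the old middle record to the old $\zeta^*$, then to the new $\zeta^*$, and then to the new middle record. Lemma \ref{lem.chain} and (H1) give
\begin{equation}\label{eq.defect}
|e_{n+1}-e_n|\le C\eps_n\rho_n^2+C\delta\rho_n^{p-1}+C\eps_{n+1}\rho_{n+1}^2\le C\delta\rho_n .
\end{equation}

\medskip
\emph{Step 4. Conclusion.} As long as the construction goes on we have $\rho_n\ge(C_2\delta)^{1/p}$. By \eqref{eq.sum} it must stop at some $n$, and then $|e_n|\le C\rho_n^p\le C\delta$. Adding the inequalities \eqref{eq.defect} and using \eqref{eq.sum} again, we get $|e_1|\le C\delta$. On the other hand, \eqref{eq.start} and Lemma \ref{lem.chain} give $e_1=b_1-f(s)+O(\delta)$. This proves \eqref{eq.goal}.

Letting $\delta\downarrow\delta_1$ and recalling \eqref{eq.delta}, we obtain
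$$
u(x_0)=b_1+M\delta_1\ge f(s)+(M-C)\delta_1\ge f(s),
$$
provided that $M\ge C$.
\end{proof}

The proof of Theorem \ref{teo.main} is complete.

\section{Singular solutions}\label{sect-ex}

\subsection{Loss of regularity}

\begin{proof}[Proof of Theorem \ref{teo.irreg}]
Take $d=2$, $\theta=1/2$ and
$$
\Phi(s_1,s_2)=\big(1-|2s_1-1|,\ s_2-s_2^2\big),\qquad h(s_1,s_2)=s_1s_2^2 .
$$
There are $m=2$ pieces, which gives $B=201$ and $k_0=340554$. With $y_0=s_2$ and $y_{n+1}=y_n-y_n^2$, the function \eqref{eq.f} is
$$
f(s_1,s_2)=\sum_{n=0}^\infty y_n^2\,\dist(s_1,2^{1-n}\Z).
$$
We have $\sum_{n\ge k}y_n^2=y_k\le1$ and $|\partial y_n/\partial s_2|\le1$, so $f$ is Lipschitz in $Q$. By Theorem \ref{teo.main} and a dilation, it is enough to check (a), (b) and (c) for $f$ in $(0,1)^2$. There $0<y_n\le1/4$ for $n\ge1$. Moreover $ny_n\to1$, because $1/y_{n+1}-1/y_n=1/(1-y_n)\to1$.

Let $z\in(0,1)$ be an odd multiple of $2^{-k}$. As functions of $s_1$, the terms of the series with $n<k$ are affine in $[z-2^{-k},z+2^{-k}]$. The term $n=k$ has a peak at $z$, and the terms with $n>k$ vanish at all the multiples of $2^{-k}$. Hence the jump of $\partial_1f$ at $s_1=z$ is
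$$
-2y_k^2+2\sum_{n>k}y_n^2=2y_k(1-2y_k)>0,
$$
which proves (a). For the same reasons,
\begin{equation}\label{eq.second}
f(z+2^{-k},s_2)+f(z-2^{-k},s_2)-2f(z,s_2)=-2^{1-k}y_k^2 .
\end{equation}
Every $s_1$ is within $2^{-k}$ of such a $z$. If the upper limit in (b) were finite at some point, the left hand side of \eqref{eq.second} would be $O(2^{-k(1+\alpha)})$. This is impossible since $ky_k\to1$.

Finally, let $J\subset(0,1)$ be a dyadic interval and let $k$ be large. Adding \eqref{eq.second} over the points $z\in J$ we find
$$
\int_J|\partial_1f(s_1+2^{-k},s_2)-\partial_1f(s_1,s_2)|\,ds_1\ge|J|\,y_k^2 .
$$
We integrate in the remaining variables and use Fatou's lemma. In any box, the $L^1$ norm of this increment of $\partial_1f$ is at least $c/k^2$ for $k$ large. For a function in $W^{\alpha,1}$ or in $BV$ it would be locally $O(2^{-k\alpha})$. This proves (c).
\end{proof}

\subsection{Undecidability}

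\begin{proof}[Proof of Theorem \ref{teo.undec}]
A register machine has instructions numbered $0,\dots,H$ and finitely many registers that hold nonnegative integers $n_1,\dots,n_k$. Instruction $H$ halts. Each of the others has one of two forms: add one to a given register and go to a given instruction; or go to a given instruction if a given register is zero, and otherwise subtract one from it and go to another given instruction. There is a machine for which the set of configurations from which it eventually halts is undecidable, \cite{Mi}.

Let $d=k+1$ and represent the configuration $(i;n_1,\dots,n_k)$ by the point
$$
(i/H,\ 2^{-n_1},\dots,2^{-n_k})\in Q .
$$
Consider the sets $\{i/H\}\times J_1\times\dots\times J_k$, where each factor $J_1,\dots,J_k$ is $[0,1/2]$ or $\{1\}$. On each of them, one step of the machine is given by an affine map with values in $Q$. This map resets the first coordinate and halves or doubles at most one other coordinate. For $i=H$ we take the identity.

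These sets are faces of the grid with nodes $\{0,1/H,\dots,1\}\times\{0,1/2,1\}^k$, and each node lies in exactly one of them. Multilinear interpolation of the values at the nodes defines a piecewise polynomial map $\Phi:Q\to Q$ that extends all those affine maps. Let $h(s)=\max\{0,Hs_1-H+1\}$, and take a rational $\theta\in(0,1)$ with $\theta\operatorname{Lip}(\Phi)<1$.

The function \eqref{eq.f} is Lipschitz, and it vanishes at the point that represents a configuration if and only if the machine never halts from it. Now we apply Theorem \ref{teo.main}, rescale $B_R$ to $B_1$, and multiply $g$ by a positive integer to clear the denominators.
\end{proof}

\subsection{A gradient jump in every dimension}

\begin{proof}[Proof of Theorem \ref{teo.cubic}]
Clearly $u=g$ on $\partial B_1$. For fixed $(x_3,x'')$, the function $u$ equals, up to a constant,
$$
(x_3-|x_3|)\,x_1^2-(x_3+|x_3|)\,x_2^2-(3+|x_3|)\,|x'|^2,
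$$
which is concave in the $j$ variables $(x_1,x_2,x')$. The Hessian of any test function that touches $u$ from below is therefore nonpositive on a subspace of dimension $j$. Thus $u$ is a supersolution.

In $B_1$ we have $u=\max\{u^+,u^-\}$ with $u^\pm=g\pm x_3(1-|x|^2)$. As functions of the $N-j$ variables $y=(x_3,x'')$, the polynomials $u^\pm$ equal $3|y|^2\mp x_3|y|^2$ plus an affine function. They are convex for $|y|\le1$, since the Hessian of $x_3|y|^2$ has norm at most $6|y|$. In addition, $u^+$ does not depend on $x_1$ and $u^-$ does not depend on $x_2$. Hence each $D^2u^\pm$ is nonnegative on a subspace of dimension $N-j+1$, that is, $\lambda_j(D^2u^\pm)\ge0$. Being the maximum of two subsolutions, $u$ is a subsolution.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} E. Asarin and O. Maler, \emph{Achilles and the Tortoise climbing up the arithmetical hierarchy}, J. Comput. System Sci. 57 (1998), 389--398.

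\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976), 1--44.

\bibitem{BGI} I. Birindelli, G. Galise and H. Ishii, \emph{A family of degenerate elliptic operators: maximum principle and its consequences}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 417--441.

\bibitem{BHPR} P. Blanc, J. Han, M. Parviainen and E. Ruosteenoja, \emph{Game-theoretic approach to H\"older regularity for PDEs involving eigenvalues of the Hessian}, Potential Anal. 59 (2023).

\bibitem{BR} P. Blanc and J. D. Rossi, \emph{Games for eigenvalues of the Hessian and concave/convex envelopes}, J. Math. Pures Appl. 127 (2019), 192--215.

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for the degenerate Monge--Amp\`ere equation}, Rev. Mat. Iberoamericana 2 (1986), 19--27.

\bibitem{CMPP} R. Cardona, E. Miranda, D. Peralta-Salas and F. Presas, \emph{Constructing Turing complete Euler flows in dimension 3}, Proc. Natl. Acad. Sci. USA 118 (2021).

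\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{DF} G. De Philippis and A. Figalli, \emph{Optimal regularity of the convex envelope}, Trans. Amer. Math. Soc. 367 (2015), 4407--4422.

\bibitem{FG} F. Ferrari and G. Galise, \emph{A regularity result for a class of non-uniformly elliptic operators}, arXiv:2103.04641.

\bibitem{FV} F. Ferrari and A. Vitolo, \emph{Regularity properties for a class of non-uniformly elliptic Isaacs operators}, Adv. Nonlinear Stud. 20 (2020), 213--241.

\bibitem{HL} F. R. Harvey and H. B. Lawson, Jr., \emph{Dirichlet duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. 62 (2009), 396--443.

\bibitem{Ho} A. J. Hoffman, \emph{On approximate solutions of systems of linear inequalities}, J. Research Nat. Bur. Standards 49 (1952), 263--265.

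\bibitem{Lip} \emph{Interior Lipschitz estimates for a class of degenerate elliptic equations}, preprint (2026), arXiv:2612.08925.

\bibitem{KS} R. V. Kohn and S. Serfaty, \emph{A deterministic-control-based approach to motion by curvature}, Comm. Pure Appl. Math. 59 (2006), 344--407.

\bibitem{KCG} P. Koiran, M. Cosnard and M. Garzon, \emph{Computability with low-dimensional dynamical systems}, Theoret. Comput. Sci. 132 (1994), 113--128.

\bibitem{Kr} N. V. Krylov, \emph{On the general notion of fully nonlinear second-order elliptic equations}, Trans. Amer. Math. Soc. 347 (1995), 857--895.

\bibitem{MM} Y. Martinez-Maure, \emph{Contre-exemple \`a une caract\'erisation conjectur\'ee de la sph\`ere}, C. R. Acad. Sci. Paris S\'er. I Math. 332 (2001), 41--44.

\bibitem{Mi} M. L. Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem{MS} C. Mooney and O. Savin, \emph{Non-$C^1$ solutions to the special Lagrangian equation}, Duke Math. J. 173 (2024).

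\bibitem{Mo} C. Moore, \emph{Unpredictability and undecidability in dynamical systems}, Phys. Rev. Lett. 64 (1990), 2354--2357.

\bibitem{NTV} N. Nadirashvili, V. Tkachev and S. Vl\u{a}du\c{t}, \emph{A non-classical solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math. 231 (2012), 1589--1597.

\bibitem{OS} A. M. Oberman and L. Silvestre, \emph{The Dirichlet problem for the convex envelope}, Trans. Amer. Math. Soc. 363 (2011), 5871--5886.

\bibitem{Pa} G. Panina, \emph{New counterexamples to A. D. Alexandrov's hypothesis}, Adv. Geom. 5 (2005), 301--317.

\bibitem{Ta} T. Tao, \emph{On the universality of potential well dynamics}, Dyn. Partial Differ. Equ. 14 (2017), 219--238.

\end{thebibliography}

\end{document}
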